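\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\riem}{\hat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}
\title[Smooth geometrization of expanding coverings]{Smooth geometrization of expanding branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every expanding branched covering of $S^2$ without recurrent critical points is topologically conjugate to a $C^\infty$ map. The postcritical set may be infinite, so this solves the smoothing problem for all topologically coarse expanding conformal maps of the sphere. If the postcritical set is finite, the model can be taken real algebraic. The starting point is the canonical geometrization of Thurston maps of Selinger and Yampolsky \cite{SY}.
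\end{abstract}
\maketitle

\section{Introduction}

A branched covering $f:S^2\to S^2$ is {\it expanding} if the components of the iterated preimages of a small disk shrink to points. This condition is topological, and one would like to know how much geometry it forces. An expanding covering of the torus is conjugate to a linear map. On the sphere, Thurston obstructions \cite{DH} may prevent $f$ from being conjugate to a rational map. The {\it smoothing problem} asks whether $f$ is at least conjugate to a $C^\infty$ map.

The problem has been studied for Thurston maps, whose postcritical set is finite. In that form it is due to Pilgrim and is listed among the open problems in \cite{BM}; see also \cite{HP3}. Li \cite{Li} showed that the answer is negative if $f$ has a periodic critical point. Bartholdi and Dudko \cite{BD} proved that a Thurston map without Levy cycles, unless it is doubly covered by a torus endomorphism, is equivalent to a map which expands a Riemannian orbifold metric. This gives smooth representatives in that setting. Their construction uses a decomposition along a multicurve, and depends on having finitely many marked points.

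The natural class for the problem is larger. The {\it topologically coarse expanding conformal (cxc)} maps of Ha\"{\i}ssinsky and Pilgrim \cite{HP1,HP2} are the topological counterparts of semihyperbolic rational maps. They are expanding, have no recurrent critical points, and may be obstructed. Their critical orbits may be infinite and may accumulate on other critical points. We know of no earlier smoothing theorem for such maps. Our main result applies to all of them:

\medskip\noindent
{\bf Main Theorem I.} {\it An expanding branched covering of $S^2$ without recurrent critical points is topologically conjugate to a $C^\infty$ map of $\riem$ which is a local diffeomorphism away from its critical points.}

\medskip\noindent
For Thurston maps we improve smoothness to algebraicity. A diffeomorphism of $\riem=\{x^2+y^2+z^2=1\}$ is {\it birational} if it and its inverse are given by real rational functions whose denominators do not vanish on the sphere.

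\medskip\noindent
{\bf Main Theorem II.} {\it An expanding Thurston map without periodic critical points is topologically conjugate to $F\circ\psi$, where $F$ is a complex rational map and $\psi$ is a birational diffeomorphism. In particular, it has a real-analytic model.}

\medskip
The idea we take from \cite{SY} is that an obstructed map still has a geometry. Once Levy cycles are excluded, the pieces of its canonical decomposition are rational or affine, including the pieces with parabolic orbifolds and extra marked points. In \S\ref{s:pcf} we assemble these pieces into one map. This is a plumbing construction, as in \cite{BD}, carried out with enough control at the marked points to survive perturbation.

In \S\ref{s:park} we make the critical orbits of a general map finite, one at a time. In \S\ref{s:release} we restore them in the smooth category, using two lemmas from \S\ref{s:tools}. This is not a small perturbation, and it raises two difficulties. The derivative along a critical orbit may be far from conformal, which we compensate by making the critical point infinitely flat. Moving a critical value may also destroy expansion, which we recover with Tutte's embedding theorem. We also borrow nice sets (cf.\ \cite{RL}), binding periods \cite{BC}, and Pesin's Lyapunov norms.

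\section{Preliminaries}

\subsection*{Expanding coverings}
Branched coverings preserve orientation and have degree at least $2$. We write $C_f$ for the critical set and $P_f$ for the closure of $\bigcup_{n\ge1}f^n(C_f)$. A {\it pullback of level $n$} of a connected set $B$ is a component of $f^{-n}(B)$.

\begin{defn}
The map $f$ is {\it expanding} if there are $\delta_0>0$ and $\eps_n\to0$ such that all level $n$ pullbacks of balls of radius $\delta_0$ have diameter at most $\eps_n$.
\end{defn}

The choice of metric on $S^2$ is immaterial. An expanding map has the following two properties; the second is obtained by lifting paths.
\begin{itemize}
\item[(E1)] The pullbacks of a small connected set are small, uniformly in the level.
\item[(E2)] For every $y$ the set $f^{-n}(y)$ is $O(\eps_n)$-dense.
\end{itemize}
For critical points, write $c'\prec c$ if $c'$ is in the closure of $\{f^n(c):n\ge1\}$. The map is {\it non-recurrent} if $c\prec c$ never holds. In that case $\prec$ is a strict partial order.

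\subsection*{Thurston maps and their decompositions}
We use the terminology of \cite{SY}. Let $f$ be a Thurston map and $P=P_f$. If $f$ is expanding, then $\#P\ge3$. Also, $f$ then has no Levy cycle, since degree one lifts of a fixed curve shrink. Thurston equivalent expanding maps are topologically conjugate \cite[Theorem 11.1]{BM}.

Let $\Gamma$ be a completely invariant multicurve. Up to equivalence, $f$ is in Pilgrim's standard form \cite{Pil2} with respect to disjoint closed annuli $A_\gamma$, $\gamma\in\Gamma$. The closures of the complementary components are the {\it thick parts}. Components of preimages are called {\it lifted annuli} and {\it lifted thick parts}. A lifted annulus is {\it essential} if it is homotopic to a curve of $\Gamma$. Any other lifted annulus $\delta$ cuts off a disk with at most one point of $P$. Its union with that disk is a {\it pendant disk with collar} $\delta$. The standard form has the following structure.
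\begin{itemize}
\item[(S1)] A thick part $S$ consists of a lifted thick part $S^*\supset\partial S$ and pendant disks.
\item[(S2)] An annulus $A_\gamma$ is a chain $\delta_1,B_1,\dots,B_{k-1},\delta_k$. The $\delta_i$ are the essential lifted annuli homotopic to $\gamma$. Each $B_i$ is an annulus made of one lifted thick part and pendant disks.
\item[(S3)] A pendant disk consists of its collar, one lifted thick part, and smaller pendant disks.
\end{itemize}
If $D_i$ is the degree of $f$ on $\delta_i$, the Thurston matrix is $(M\omega)_\gamma=\sum_i\omega_{f(\delta_i)}/D_i$.

Turn each thick part into a sphere by attaching caps, whose centers we call {\it nodes}. Mark the nodes and the points of $P$. The {\it patched map} $\hat f$ equals $f$ on each $S^*$. It sends each complementary disk of $S^*$ onto a cap as a power map, centered at the marked point of the disk if there is one.

\begin{theorem}[Canonical geometrization \cite{Pil1,Sel,SY}]\label{t:geom}
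The canonical obstruction $\Gamma$ of $f$, if non-empty, is completely invariant and admits a positive vector $\omega$ with $M\omega\ge\omega$. Every first return map of $\hat f$ which is neither a homeomorphism nor a $(2,2,2,2)$-map is equivalent to a marked rational map.
\end{theorem}

If $\Gamma=\emptyset$, the second assertion refers to $\hat f=f$.

\section{Smooth and algebraic models of Thurston maps}\label{s:pcf}

Consider a Thurston map $g=F\circ\psi$, with $F$ rational and $\psi$ a smooth diffeomorphism. A {\it cone metric} is a conformal metric $\mu$ which is continuous and positive off $P_g$, and near each point of $P_g$ has the form $e^{u}|z|^{\beta-1}|dz|$ with $u$ continuous and $0<\beta\le1$. Off $g^{-1}(P_g)$ put $\kappa_g(x)=\|Dg(x)^{-1}\|_\mu$.

\begin{defn}
We call $g$ a {\it model} if it is holomorphic near $P_g$ and, for some cone metric, $\kappa_g$ extends continuously to $\riem$ and satisfies, for some $n_0$,
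\begin{equation}\label{e:model}
\kappa_g(x)\,\kappa_g(g(x))\cdots\kappa_g(g^{n_0-1}(x))\le 1/2\quad\text{for all }x.
\end{equation}
\end{defn}

A model is expanding. Indeed, cover the sphere by round disks which meet $P_g$ at most in their centers. A pullback of such a disk contains one preimage of the center, and the radii lift to exponentially short paths. This argument only needs $\kappa_g$ to be bounded and the products in (\ref{e:model}) to be at most $3/4$.

\begin{prop}\label{p:model}
An expanding Thurston map $f$ without periodic critical points is equivalent, and hence conjugate, to a model.
\end{prop}

We first assume that $f$ is not a $(2,2,2,2)$-map, and put it in standard form along its canonical obstruction $\Gamma$. Let $d=\deg f$. Let $\nu$ be twice the orbifold weight of $f$ on $P$, and $1$ elsewhere. Then $\nu(x)\deg_xf$ divides $\nu(f(x))$.

\subsection*{The pinched surface}
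Since there is no Levy cycle, we have:
\begin{itemize}
\item[(L)] Among any $\#\Gamma$ essential lifted annuli with $\delta_{j+1}\subset f(\delta_j)$, one has degree at least $2$.
\end{itemize}
Nodes map to nodes, and by (L) every cycle of nodes is critical. If $\Gamma\ne\emptyset$, every first return map of $\hat f$ thus has a periodic critical point, and Theorem~\ref{t:geom} applies to it.

Pull the invariant complex structures back to the remaining spheres. We obtain a holomorphic self-map $R$ of a finite union $\Sigma$ of Riemann spheres, and homeomorphisms $\chi,\chi'$, isotopic relative to the marked points, with $\chi\circ\hat f=R\circ\chi'$. Let $Z\subset\Sigma$ be the set of nodes, and set $\nu=\infty$ on $Z$. Again $\nu(x)\deg_xR$ divides $\nu(R(x))$.

B\"ottcher's theorem gives coordinates $\zeta_z$ at the nodes with $\zeta_{R(z)}\circ R=\zeta_z^{\deg_zR}$. Fix a small $r_0$. The union $O$ of the disks $\{|\zeta_z|<r_0\}$ is forward invariant. Let $\mu$ be a conformal metric on $\Sigma\sm Z$ which equals $|d\zeta_z/\zeta_z|$ on $O$, equals $|u|^{1/\nu-1}|du|$ in a coordinate at each point of $P$, and is smooth elsewhere.

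\begin{lemma}\label{l:R}
There are $c_0>0$ and $\Lambda>1$ with $\|DR^n\|_\mu\ge c_0\Lambda^n$ wherever this is defined.
\end{lemma}
\begin{proof}
Each sphere has at least three marked points, all of weight at least $4$, so $(\Sigma,\nu)$ has a hyperbolic orbifold metric. By the Schwarz Lemma, $R$ does not contract it. The degree of $R^k$ on each sphere tends to infinity. Comparing areas, we see that for large $k$ the map $R^k$ is an orbifold covering on no sphere. It then expands strictly, and uniformly so on the compact set $\Sigma\sm O$, where the hyperbolic metric is comparable to $\mu$.

An orbit which enters $O$ stays there. In $O$ the norm $\|DR\|_\mu$ is the local degree at the node, and (L) gives exponential growth. The entering step costs a bounded factor, since the divisibility relation bounds $\|DR\|_\mu$ from below.
\end{proof}

If $\Gamma=\emptyset$, then $R$ is a model. So assume $\Gamma\ne\emptyset$.

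\subsection*{Opening the nodes}
Let $\Sigma_T=\Sigma\sm\bigcup_z\{|\zeta_z|<e^{-T}\}$, and fix $h>d\,|\log r_0|$. After an isotopy of $\chi$, lifted to $\chi'$, the map $\chi$ identifies the union of the thick parts with $\Sigma_h$.

For a large parameter $L$, join the two nodes $z,z'$ of each $\gamma$ by the relation $\zeta_z\zeta_{z'}=e^{-L\omega_\gamma}$. In the coordinate $t+i\theta=-\log\zeta_z$, this makes $A_\gamma$ the flat cylinder $h\le t\le L\omega_\gamma-h$. We identify $A_\gamma$ with this cylinder by a fixed homeomorphism followed by an affine stretch in $t$. Thus $S^2$ becomes a Riemann sphere $X$ with a cone metric $\mu$. For fixed $T$ and large $L$ we have $\Sigma_T\subset X$.

Let $X'$ be $S^2$ with the pulled back complex structure and the metric $\mu'=f^*\mu$. On lifted thick parts these do not depend on $L$. The cone angle of $\mu'$ at a point $x$ is at most $2\pi/\nu(x)$, and it is at most $\pi$ if $x\in f^{-1}(P)\sm P$.

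At each end of a lifted annulus of degree $D$ there is an {\it end coordinate} $\zeta$ with $\zeta^D=\zeta_z\circ f$. It is defined on the annulus and slightly beyond that end, and $\mu'=D|d\zeta/\zeta|$. The product of the two end coordinates is a constant which tends to $0$ as $L\to\infty$, and whose argument is independent of $L$.

\begin{lemma}\label{l:pendant}
Let $\Delta\subset X'$ be a pendant disk whose collar $\delta$ has degree $D$ and outer end coordinate $\zeta$. Put $\beta=1/\nu(x)$ if $\Delta\cap P=\{x\}$, and $\beta=1$ otherwise. There is a diffeomorphism $\psi_\Delta:\Delta\to\{|u|\le e^{-h/D}\}$, continuous in $L$, with the following properties.
\begin{enumerate}
\item It equals $\zeta$ on $\delta$. It is holomorphic near the marked point and sends it to $0$.
\item The norm of its derivative, from $\mu'$ to $|u|^{\beta-1}|du|$, equals $|\zeta|^\beta/D$ on $\delta$, and tends to $0$ uniformly on $\Delta\sm\delta$ as $L\to\infty$.
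\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on (S3). Let $B$ be the lifted thick part and let $\Delta_i$ be the smaller disks, with outer coordinates $\zeta_i$. Let $\zeta'$ be the inner end coordinate of $\delta$, and $q_L=\zeta\zeta'$.

Fix a smooth embedding $j:B\to\C$, independent of $L$, which equals $1/\zeta'$ near $\delta$ and has the form $a_i+b_i\zeta_i$ near $\Delta_i$. If the marked point is in $B$, let $j$ be holomorphic near it and send it to $0$. If it is in $\Delta_i$, let $a_i=0$. Extend $j$ to $\Delta_i$ by $a_i+b_i\psi_{\Delta_i}$. Its derivative is bounded independently of $L$: on $\Delta_i$ by induction, and on $B$ by the comparison of cone angles. Put $\psi_\Delta=q_Lj$ on $\Delta\sm\delta$. This multiplies the bound by $|q_L|^\beta$.
\end{proof}

We now define a diffeomorphism $\phi:X'\to X$.

(a) On $S^*$ let $\phi=\chi'$, which is conformal onto a component of $R^{-1}(\Sigma_h)$. The end coordinates extend to conformal coordinates on the complementary disks of the image. In these coordinates, extend $\phi$ to the pendant disks by $\psi_\Delta$. At a boundary curve of $S$ we normalize the end coordinate to be $\zeta_z\circ\chi'$. It remains to map each $A_\gamma$ onto the cylinder
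$$\tilde A_\gamma=\{h/D_1\le t\le L\omega_\gamma-h/D_k\}\supset A_\gamma .$$

(b) Fix a smooth embedding of the lifted thick part of $B_i$ into a cylinder of length $1$. We take it of the form $\pm\log\zeta+{\rm const}$ near the two ends, and affine in the end coordinate near each pendant disk. Extend it over these disks using $\psi_\Delta$. On $B_i$ let $\phi$ be this map followed by a translation.

(c) On $\delta_i$ use the flat coordinate $t+i\theta$ with $0\le t\le l_i$ and $\theta\in\R/2\pi\Z$. Choose a cutoff $\eta_i(t)\in[0,1]$, continuous in $L$, which is $0$ within $\sqrt L$ of the ends and $1$ beyond $2\sqrt L$. Put $\phi(t,\theta)=(\alpha_i(t),\theta+\tau_i(t))$, where
$$\alpha_i'=1-(1-a)\eta_i,\qquad \tau_1'=b\,\eta_1\Big/\!\int\!\eta_1,\qquad \tau_i'=0\ \ (i>1).$$
The additive constants in (b) and (c) are determined successively, starting at the first end of $A_\gamma$. We choose $a$ and $b$ so that $\phi$ agrees with (a) at the last end. Since $\sum l_i=L(M\omega)_\gamma+O(1)$, we have $a\to\omega_\gamma/(M\omega)_\gamma\in(0,1]$. The number $b$ is determined modulo $2\pi$ and is independent of $L$.

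With $b$ fixed, $\phi$ is continuous in $L$, so its isotopy class relative to $P$ is constant. By the Alexander trick, it induces the class of $\chi^{-1}\chi'$ on the patched spheres, and this class is trivial. Hence $\phi$ is a product of Dehn twists about $\Gamma$ \cite[Proposition 3.20]{FM}. Changing the numbers $b$ by fixed multiples of $2\pi$, we make $\phi$ isotopic to the identity.

\subsection*{Expansion}
The map $g=f\circ\phi^{-1}:X\to X$ is equivalent to $f$ and is holomorphic near $P$. Uniformizing $X$ and $X'$ puts it in the form $F\circ\psi$. We have $\kappa_g(\phi(y))=\|D\phi(y)\|$, which extends continuously by the comparison of cone angles. By construction $\kappa_g\le C_0$, with $C_0\ge1$ independent of $L$. Also, $\kappa_g\le(1+o(1))/D$ on $\phi(\delta)$ if $\delta$ is essential of degree $D$.

Fix $n_0$ and put $\eps=C_0^{1-n_0}/2$. By Lemma~\ref{l:pendant} there is $T_0\ge h$ such that, for large $L$, we have $\|D\phi\|\le\eps$ on the maximal pendant disks, except on the parts $|\zeta|^D\ge e^{-T_0}$ of their collars. So for large $L$, every $x$ with $\kappa_g(x)>\eps$ has two properties:
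\begin{itemize}
\item[(i)] either $x\in\phi(\delta)$ with $\delta$ essential, or $g(x)\in\Sigma_{T_0}$;
\item[(ii)] if $x\in\Sigma_T$ with $T_0\le T\le d^{n_0}T_0$, then $g(x)=R(x)\in\Sigma_{dT}$ and $\kappa_g(x)=1/\|DR(x)\|_\mu$.
\end{itemize}
For (ii), note that at $\phi^{-1}(x)$ the map $\phi$ is either $\chi'$ or the identity in an end coordinate.

Consider an orbit $x_0,\dots,x_{n_0-1}$. If some $\kappa_g(x_j)\le\eps$, then (\ref{e:model}) holds. Otherwise, let $i$ be the number of initial points which lie in images $\phi(\delta_j)$ of essential lifted annuli. The cylinders $\tilde A_\gamma$ are disjoint, so $\delta_{j+1}\subset f(\delta_j)$. By (L) these points contribute at most $2\cdot2^{-\lfloor i/\#\Gamma\rfloor}$ to the product when $L$ is large. The point $x_i$ contributes at most $C_0$. By (i) and (ii) the remaining points follow $R$, and Lemma~\ref{l:R} applies.

The product is therefore at most $C_1\lambda^{n_0}$, where $C_1$ and $\lambda<1$ do not depend on $n_0$ or $L$. Choosing first $n_0$ and then $L$, we obtain (\ref{e:model}).

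\subsection*{The case of $(2,2,2,2)$-maps}
Here $f$ is equivalent to the quotient of an affine map $\mathcal L(w)=Aw+b$ by the group generated by $\Z^2$ and $w\mapsto-w$. The map $f$ itself has a lift with $\tilde f(w+k)=\tilde f(w)+Ak$ for $k\in\Z^2$ \cite[\S3]{SY}. Since $f$ is expanding, $\tilde f^{-n}$ shrinks unit segments uniformly. Applying it to the segment from $\tilde f^n(0)$ to $\tilde f^n(k)$ gives $|k|\le o(1)(|A^nk|+1)$, uniformly in $k$. So $\|A^{-n}\|\to0$, and we may identify $\R^2$ with $\C$ so that $\|A^{-1}\|<1$.

By polar decomposition, there is a smooth path $A_s$ from a complex scalar to $A$ with $\|A_s^{-1}\|<1$. Let $s(r)$ be $0$ near $0$ and $1$ outside a small interval, with $|rs'(r)|$ small. The odd map $w\mapsto A_{s(|w|)}w$ has derivative close to $A_{s(|w|)}$, so it is an expanding diffeomorphism.

Alter $\mathcal L$ in this way around every point of $\mathcal L^{-1}(\frac12\Z^2)$. The result descends to a smooth map $g$, which is equivalent to $f$ by the Alexander trick. It is holomorphic near $g^{-1}(P)$, and pulling back the complex structure writes it as $F\circ\psi$. In the flat metric, $\kappa_g$ is continuous and less than $1$. This completes the proof of Proposition~\ref{p:model}.

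\begin{proof}[Proof of Main Theorem II]
Let $g=F\circ\psi$ be a model of $f$. Birational diffeomorphisms are $C^\infty$-dense among diffeomorphisms of the sphere \cite{KM}. We can moreover approximate $\psi$ by a birational $\tilde\psi$ with $\tilde\psi=\psi$ on $P$. Indeed, on $\{|z|^2+y^2=1\}\subset\C\times\R$, the maps
$$(z,y)\mapsto\Big(z\,\frac{1+iq(y)}{1-iq(y)},\,y\Big),\qquad q\in\R[y],$$
are birational, and they rotate finitely many points of distinct heights independently. A composition of two of them, with generic axes, realizes any small displacement of a finite set.

Now $\eta=\psi^{-1}\tilde\psi$ is $C^1$-close to the identity and fixes $P$. It is thus isotopic to the identity relative to $P$, and its bi-Lipschitz constant for $\mu$ is close to $1$. Hence $\tilde g=F\circ\tilde\psi=g\circ\eta$ is equivalent to $g$, and $\kappa_{\tilde g}\le(1+o(1))\,\kappa_g\circ\eta$. As $\kappa_g$ is continuous, the products (\ref{e:model}) for $\tilde g$ are at most $3/4$. So $\tilde g$ is expanding, and therefore conjugate to $f$.
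\end{proof}

\section{Making a critical orbit finite}\label{s:park}

In this section $f$ is any expanding covering and $c\in C_f\sm P_f$.

\begin{lemma}\label{l:nice}
There are simply connected domains $V\ni c$ and $N\supset\bar V$, and a point $v_0\in f(V)$, such that:
\begin{enumerate}
\item $\bar N$ misses $P_f$ and $C_f\sm\{c\}$, and the pullbacks of $N$ shrink with the level;
\item $f$ maps $V$ and $N$ properly onto simply connected domains, with degree $\deg_cf$;
\item $f^j(\partial V)\cap N=\emptyset$ for all $j\ge1$;
\item the orbit of $v_0$ is finite and misses $\bar N\cup C_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that the components of $\Omega=\bigcup_{j\ge0}f^{-j}(N)$ are arbitrarily small if the domain $N\ni c$ is small enough. Let $\eta<\min(\delta_0,\dist(c,P_f))$, and choose $J$ with $\eps_j<\eta/2$ for $j\ge J$. Let $N\subset B(c,\eta/2)$ be so small that $f^j(N)$ misses $B(c,\eta)$ for $1\le j<J$.

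Let $W_k$ be the component of $\bigcup_{j\le k}f^{-j}(N)$ containing $N$. We prove by induction that $W_k\subset B(c,\eta)$. Let $W$ be a component of $\bigcup_{1\le j\le k}f^{-j}(N)$ which meets $N$, and let $j$ be the least level occurring in it. Then $f^j(W)\subset W_{k-j}\subset B(c,\eta)$. Hence $j\ge J$ and $\operatorname{diam}W<\eta/2$, as required. In the same way, every component of $\bigcup_{j\le k}f^{-j}(N)$ lies in a pullback of $B(c,\eta)$, and (E1) proves the assertion.

By (E2), a small closed disk around $c$ contains a pullback of itself, which is univalent. So there is a periodic point $p\notin P_f$. Fix $\rho>0$ so that all pullbacks of balls of radius $\rho$ are much smaller than $\dist(c,P_f)$ and than the distances between critical values. These pullbacks are simply connected. For large $m$, the $f^m$-preimage $Y$ of the cycle of $p$ is $\rho/4$-dense. It is finite and forward invariant, and it contains no critical point.

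Take $n$ large, and let $N$ be the level $n$ pullback of $B(f^n(c),\rho)$ containing $c$. Then $\bar N$ misses $Y$, and the components of $\Omega$ have diameter less than $\rho/4$. Add to $B(f^n(c),\rho/4)$ all components of $\Omega$ which meet it, and fill in the holes. We get a simply connected domain $B'\Subset B(f^n(c),\rho)$ whose boundary misses $\Omega$. Let $V$ be its pullback containing $c$, and choose $v_0\in f(V)$ with $f^{n-1}(v_0)\in Y$. For $1\le j\le n$ the set $f^j(N)$ is small and meets $P_f$, so it misses $\bar N$. All four properties follow.
\end{proof}

\begin{defn}
A {\it modification} of $f$ is a branched covering $f_1$ which equals $f$ outside $V$ and maps $V$ onto $f(V)$ with a single critical point. We require the closure of the orbit of its critical value to miss $\bar N$.
\end{defn}

The other critical orbits are unchanged, so all $f_1$-pullbacks of $N$ are univalent. By (3), one of positive level either lies in $V$ or misses $\bar V$. Call the $f_1$-pullbacks of $V$ {\it pieces}. It follows that two distinct pieces either have disjoint closures, or one is compactly contained in the other.

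The maximal pieces, which we call {\it holes}, are the domains of first entry to $V$. They are the same for $f_1$ and $f$, so their diameters tend to $0$. The maximal pieces properly contained in $V$ are the {\it return domains}. They have the form $b(V)$, where $b:N\to V$ is an inverse branch of an iterate; we call $b$ a {\it return branch}.

\begin{lemma}\label{l:crit}
If the diameters of the pieces tend to $0$ with the level, then $f_1$ is expanding.
\end{lemma}
\begin{proof}
Let $B_0,\dots,B_n$ be successive $f_1$-pullbacks of a ball of small fixed radius. Until they meet $\bar V$ they are $f$-pullbacks. By (E1), the first one $B_j$ which meets $\bar V$ lies in $N$. The next one $B_{j'}$ which meets $\bar V$ then lies in $V$. If $n-j'$ is large, $B_n$ lies in a small piece.

Otherwise, if $n$ is large, $j$ or $j'-j$ is large. Apart from their last steps, these two stretches consist of $f$-pullbacks. So $B_{j'}$ is small by the expansion of $f$, and it stays small under boundedly many further pullbacks. The same reasoning applies if $j$ or $j'$ does not exist.
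\end{proof}

\begin{lemma}\label{l:conj}
Two expanding modifications $f_1,f_2$ with the same critical value are topologically conjugate.
\end{lemma}
\begin{proof}
We lift isotopies, as in \cite[\S4.1]{SY}. Covering theory gives a homeomorphism $h_1$, compactly supported in $N$, with $f_2h_1=f_1$. It is isotopic to $h_0={\rm id}$ within $N$, and so relative to the common postcritical set. Lifting repeatedly, we get homeomorphisms with $f_2h_{n+1}=h_nf_1$, and isotopies from $h_n$ to $h_{n+1}$.

Let $\alpha_n(x)$ be the resulting path from $x$ to $h_n(x)$. Let $K_n$ be the least number such that every $\alpha_n(x)$ splits into $K_n$ arcs of diameter less than $\delta_0$; here $\delta_0$ and $\eps_m$ refer to $f_2$. The path $\alpha_{m+n}(x)$ is $\alpha_m(x)$ followed by an $f_2^m$-lift of $\alpha_n(f_1^m(x))$. If $\eps_m<\delta_0/2$, then $K_{m+n}\le K_m+\lceil K_n/2\rceil$. So $K=\sup K_n$ is finite, and $\dist(h_m,h_{m+n})\le K\eps_m$ for all $m,n$. Thus $h_n$ converges uniformly. By symmetry so does $h_n^{-1}$, and the limit is a conjugacy.
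\end{proof}

\begin{prop}\label{p:park}
There is an expanding modification $f_0$ with critical value $v_0$.
\end{prop}
\begin{proof}
Take any modification $f_1$ with this critical value. The {\it generation} of a piece is the number of pieces properly containing it. The holes form a null sequence, and hence so do the return domains. Inverse branches are uniformly continuous on $\bar V$, so by induction the pieces of each generation form a null sequence.

A {\it fiber} is the intersection of an infinite nested sequence of pieces; it is a cellular continuum. Consider the partition of $S^2$ into fibers and single points. It is upper semicontinuous. Indeed, a fiber has a basis of saturated neighborhoods consisting of pieces. Any other point misses the closures of all pieces of some generation, so the fibers near it are small.

By Moore's theorem, the quotient map $\pi$ has a sphere as its image. Since $f_1$ maps elements of the partition onto elements, it descends to a branched covering $\bar f$ \cite[Chapter 13]{BM}. The diameters of the $\pi$-images of the pieces tend to $0$. Otherwise K\"onig's Lemma would give a fiber whose image is not a point.

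Choose a homeomorphism $h:V\to\pi(V)$ whose distance from $\pi$ tends to $0$ at $\partial V$. This is possible because a proper cellular map of surfaces can be approximated by homeomorphisms within any positive continuous function \cite{Sie}. Spread $h$ to all holes by the inverse branches of $f$ and $\bar f$. Outside the holes, where $\pi$ is injective, put $h=\pi$. The holes form a null sequence, so $h$ is a homeomorphism. It satisfies $hf=\bar fh$ outside $V$. Thus $f_0=h^{-1}\bar fh$ is a modification with critical value $v_0$, and it is expanding by Lemma~\ref{l:crit}.
\end{proof}

\section{Two smooth constructions}\label{s:tools}

\subsection*{Flat polar coordinates}
For $T\ge2$, we write $\poly(T)$ for a quantity bounded by a fixed power of $T$. Consider a family of planar maps $e$ with $e(0)=0$, each given with a number $T\ge2$. We say that $e$ is {\it $T$-tame} if it is a smooth embedding of a disk $|z|\le1/\poly(T)$, on which $\|(De)^{-1}\|$ and each $\|D^je\|$ are at most $\poly(T)$. The exponents may depend on $j$, but are uniform over the family. Tameness is preserved by inversion and by boundedly many compositions.

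\begin{lemma}\label{l:flat}
Let $e_i$, $i\ge1$, be orientation preserving and $(i+1)$-tame. Suppose that for some $\lambda<1$,
\begin{equation}\label{e:ladder}
\|D(e_{j+1}\circ\dots\circ e_i)(0)\|\le\poly(i+1)\,\lambda^{i-j},\qquad 0\le j<i.
\end{equation}
Then there is a diffeomorphism $\sigma$ of $[t_0,\infty)\times\R/2\pi\Z$ onto a punctured neighborhood of $0$, oriented like $e^{-t+i\theta}$, such that:
\begin{enumerate}
\item $\sigma$ and each of its derivatives decay exponentially in $t$;
\item near $p=(t,\theta)$ we have $\sigma=e_1\circ\dots\circ e_i\circ\beta$ with $i=\lfloor t\rfloor$, where $|\beta(p)|\le1/i$ and $\beta(p+\cdot)-\beta(p)$ is $i$-tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $M_i=De_i(0)$, fix $\lambda<\lambda_1<\lambda_2<1$ with $\lambda_2>1/2$, and define
$$|\xi|_i^2=\sum_{j=0}^i\lambda_1^{2(j-i)}|M_{j+1}\cdots M_i\xi|^2.$$
Then $|\xi|\le|\xi|_i\le\poly(i+1)|\xi|$ and $|M_i\xi|_{i-1}\le\lambda_1|\xi|_i$.

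Let $L_i$ be an orientation preserving linear map of the unit disk $\mathbb D$ onto the $|\cdot|_i$-ball of radius $i^{-q}$. Write $\tilde e_i=L_{i-1}^{-1}e_iL_i=A_i+E_i$, where $A_i$ is the linear part. For large $q$ and all large $i$, this map is defined on $2\mathbb D$, and
$$\|A_i\|\le\lambda_1,\qquad\|A_i^{-1}\|\le\poly(i),\qquad\|E_i\|_{C^1}\le\poly(i)\,i^{-q},$$
with exponents independent of $q$. Its higher derivatives are polynomially bounded.

Write $A_{i+1}=\lambda_2SR$, where $S$ is positive symmetric with $\|S\|<1$, and $R$ is a rotation by an angle in $[0,2\pi)$. Let $\eta(\tau)$ be smooth and non-decreasing, equal to $0$ for $\tau\le1/4$ and to $1$ for $\tau\ge3/4$. Let $u_\theta=(\cos\theta,\sin\theta)$. For $\tau$ in a neighborhood of $[0,1]$ set
$$\beta_i(\tau,\theta)=\lambda_2^\tau S^{\eta(\tau)}R^{\eta(\tau)}u_\theta+\eta(\tau)E_{i+1}(\lambda_2^{\tau-1}u_\theta).$$
The first term traces strictly nested ellipses. Since $\log S<0$, its Jacobian has absolute value at least $|\log\lambda_2|\det(\lambda_2^\tau S^{\eta})\ge1/\poly(i)$. For large $q$ the second term is negligible in $C^1$, so $\beta_i$ is an immersion.

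Near $\tau=0$ we have $\beta_i=\lambda_2^\tau u_\theta$, and near $\tau=1$ we have $\beta_i=\tilde e_{i+1}(\lambda_2^{\tau-1}u_\theta)$. By a degree count, $\beta_i$ maps $\{0\le\tau\le1\}$ diffeomorphically onto $\bar{\mathbb D}\sm\tilde e_{i+1}(\mathbb D)$. Therefore the maps
$$\sigma(t,\theta)=e_1\circ\dots\circ e_i\circ L_i\circ\beta_i(t-i,\theta),\qquad i\le t\le i+1,$$
fit together smoothly, and (2) holds.

Finally, $\|D\tilde e_i\|\le\lambda_2$ for $i\ge i_0$. By the chain rule, $F_i=\tilde e_{i_0}\circ\dots\circ\tilde e_i$ satisfies
$$\|D^jF_i\|\le\lambda_2^j\|D^jF_{i-1}\|+\poly(i)\max_{1\le l<j}\|D^lF_{i-1}\|.$$
Induction on $j$ gives $\|D^jF_i\|\le\poly(i)\lambda_2^i$. This shows that $\sigma$ is defined for large $t$, and proves (1).
\end{proof}

\subsection*{Replacing a Lipschitz map by a diffeomorphism}

\begin{lemma}\label{l:tutte}
There is an absolute constant $C_*$ with the following property. Let $U\subset\C$ be a closed smooth Jordan domain. Let $G:\C\to\C$ be a smooth map with $G(U)\subset U$, equal to the identity off a compact subset of $\operatorname{int}U$. Let $m$ be a Riemannian metric with $|DG\,\xi|\le|\xi|_m$ for all tangent vectors $\xi$. Then any neighborhood of $U$ supports a diffeomorphism $H$ with $|DH\,\xi|\le C_*|\xi|_m$.
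\end{lemma}
\begin{proof}
We use Tutte's theorem in the form due to Colin de Verdi\`ere \cite{CdV}. Consider a triangulation of a strictly convex geodesic polygon of non-positive curvature whose boundary vertices are the corners. Place the interior vertices so as to minimize $\sum c_e\ell_e^2$, where $\ell_e$ is the distance between the endpoints of the edge $e$ and $c_e>0$. The theorem states that the geodesic edges then form a non-degenerate triangulation of the polygon.

Let $\Phi:U\to\bar{\mathbb D}$ be a Riemann map, and give $U$ the metric $m_0=\exp(|\Phi|^{2k})|dz|$. It lies between $|dz|$ and $e|dz|$. Its curvature is non-positive, because the exponent is subharmonic. For large $k$ the boundary is strictly convex, because the outward derivative of the exponent is large.

For small $\rho$, inscribe in $U$ an $m_0$-geodesic polygon whose sides have $m$-length about $\rho$. Triangulate it by smooth triangles which, in the metric $m$, are bi-Lipschitz to the equilateral triangle of side $\rho$ with an absolute constant. Fix the boundary vertices, and place the others so as to minimize $\sum(1+\ell_e^2/\rho^2)^p$, with lengths measured in $m_0$.

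The placement given by $G$ has all $\ell_e\le C\rho$, with $C$ absolute. For large $p$ the minimizer therefore has all $\ell_e\le2C\rho$. It also minimizes $\sum c_e\ell_e^2$ for the constants $c_e=(1+\ell_e^2/\rho^2)^{p-1}$, since both energies are convex and their differentials at this placement are proportional. So we get a geodesic triangulation.

Map each triangle to the corresponding geodesic triangle, sending barycentric coordinates to the Riemannian center of mass. In non-positive curvature the Hessian of half the squared distance is at least the identity, so this map has an absolute Lipschitz constant. It is a diffeomorphism, because the three vertices do not lie on a geodesic. Extend by the identity outside the polygon. We obtain a piecewise smooth homeomorphism with the required bound.

The usual smoothing (cf.\ \cite{MP}) preserves the bound up to a factor of $2$. Across an edge, blend the two maps by a cutoff which varies slowly in the logarithm of the distance. The derivative stays close to a convex combination of the one-sided derivatives, and these combinations are invertible. At a vertex one is left with a homeomorphism which is homogeneous of degree one. Again slowly in the logarithm of the radius, first scale it down until its derivative is negligible, and then deform it to a linear map.
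\end{proof}

\section{Restoring a critical orbit}\label{s:release}

\subsection*{Binding systems}
Let $g:\riem\to\riem$ be a smooth non-recurrent covering which is a local diffeomorphism off $C_g$. We use the metric $|dz|/(1+|z|^2)$, and put $d(x)=\dist(x,C_g)$. For each $x$ choose a rotation $\rho_x$ with $\rho_x(0)=x$, and let $[x,s](z)=\rho_x(sz)$ for $0<s\le1$. If $y=g^n(x)$, the {\it transition} from $(x,s)$ to $(y,s')$ is the local branch
$$e=[x,s]^{-1}\circ g^{-n}\circ[y,s'],\qquad e(0)=0.$$

\begin{defn}
A {\it binding system of size $\eps$} consists of small disjoint balls $W_c=B(c,r_c)$ around the critical points, with $r_c<\eps$, and of numbers $n(x)\ge1$ and $s(x)\in(0,1]$ for $x\in W_c\sm\{c\}$. With $T=\log(1/d(x))$ and $y=g^{n(x)}(x)$, we require:
\begin{itemize}
\item[(B1)] the transition from $(x,d(x))$ to $(y,s(x))$ is $T$-tame, and both $n(x)$ and $\log(1/s(x))$ are at most $\poly(T)$;
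\item[(B2)] either $s(x)=1$, or $y\in W_{c'}$ for some $c'\prec c$ and $d(y)\le s(x)$;
\item[(B3)] the points $g(x),\dots,g^{n(x)}(x)$ are within $\eps$ of $\{g^j(c):j\ge1\}$.
\end{itemize}
\end{defn}

Let $W=\bigcup W_c$. A {\it state} of {\it scale} $s$ is a pair $(x,s)$ with either $s=1$, or $x\in W$ and $d(x)\le s$. A {\it step} replaces $(x,s)$ by
$$\begin{array}{ll}
(g(x),1)&\text{if }x\notin W,\\
(x,s/2)&\text{if }x\in W\text{ and }d(x)\le s/2,\\
(g^{n(x)}(x),s(x))&\text{otherwise (a {\it binding} step).}
\end{array}$$
A {\it run} is a sequence of steps starting at scale $1$. We denote its transitions by $e_1,e_2,\dots$. An {\it excursion} is a run which starts in $W$ and stops when the scale first returns to $1$, if it ever does.

By (B2), an excursion contains at most $\#C_g$ binding steps. All its other transitions are $z\mapsto z/2$. By (B1), the scale after $i$ steps therefore satisfies $\log(1/s)\le\poly(i+1)$. This gives two estimates.
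\begin{itemize}
\item[(R1)] In any run, $e_i$ is $(i+1)$-tame, and $i$ steps use at most $\poly(i+1)$ iterates of $g$.
\item[(R2)] Within an excursion, (\ref{e:ladder}) holds with $\lambda=1/2$.
\end{itemize}

\begin{defn}
The map $g$ is {\it controlled} if, for every $\eps>0$, it has a binding system of size $\eps$ and constants $C$ and $\lambda<1$ such that
\begin{equation}\label{e:control}
\|Dg^n(x)^{-1}\|\le C\lambda^i
\end{equation}
for every run of $i$ steps from $(x,1)$ to $(g^n(x),1)$.
\end{defn}

\begin{lemma}\label{l:control}
If $g$ is controlled, every run of such a system satisfies (\ref{e:ladder}). Moreover, if $Y$ is a compact set disjoint from $P_g$, then $\sup\{\|Dg^n(x)^{-1}\|:g^n(x)\in Y\}\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
A stretch of a run is either contained in one excursion, or consists of the end of an excursion, a run between states of scale $1$, and the beginning of an excursion. So (R2) and (\ref{e:control}) give (\ref{e:ladder}).

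For the second claim, take $\eps<\dist(Y,P_g)$. The orbit of $x$ meets no critical point before time $n$, and by (B3) no binding step covers time $n$. So the run from $(x,1)$ reaches $(g^n(x),1)$. By (R1), its number of steps tends to infinity with $n$.
\end{proof}

\begin{lemma}\label{l:base}
A model $g$ with $P_g\cap C_g=\emptyset$ is controlled.
\end{lemma}
\begin{proof}
By (\ref{e:model}) the cycles in $P_g$ are repelling. Let $\eps$ be small and $\eps'=\eps/(1+\max\|Dg\|)$. For $x$ very close to $c$, put $s(x)=1$, and let $n(x)$ be the first $n$ with $\dist(g^n(x),g^n(c))\ge\eps'$. Near $c$ the map is a power map composed with diffeomorphisms, and near the cycle it is holomorphically linearizable. So $n(x)\asymp\log(1/d(x))$, and (B1)--(B3) hold. A run as in (\ref{e:control}) has $i=O(n)$ steps, so it suffices to show decay exponential in $n$.

Let $j\le n$ be the last time at which $\dist(g^j(x),P_g)\ge\eps'$. The density of $\mu$ is bounded below everywhere, and bounded above at $g^j(x)$. So (\ref{e:model}) gives exponential decay up to time $j$. If $j<n$, then $g^j(x)\notin W$, since a binding step ends at distance at least $\eps'$ from $P_g$. Hence the next iterate costs a bounded factor. After that, or throughout if there is no such $j$, the orbit follows an orbit in $P_g$ and expands exponentially.
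\end{proof}

\subsection*{The inductive step}

\begin{prop}\label{p:step}
Let $f$, $V$, $N$, $f_0$ be as in \S\ref{s:park}, with $f$ non-recurrent. If $f_0$ is conjugate to a controlled map, then so is $f$.
\end{prop}

After conjugating, we may assume that $g=f_0$ is itself controlled. From now on $c$ denotes the critical point of $g$ in $V$, and $k$ its local degree. Let $v\in g(V)$ be the critical value of $f|V$. Its orbit stays away from $\bar N$, and is the same for $f$ and $g$. We shall construct a controlled expanding modification with critical value $v$. By Lemma~\ref{l:conj}, this proves the proposition.

\medskip\noindent
{\bf Step 1: a flat critical point.}
Fix a binding system for $g$ satisfying (\ref{e:control}), so small that the orbit of $v$ meets $W_{c'}$ only if $c'$ is in the closure of that orbit. Let $(v_i,s_i)$, with $v_i=g^{n_i}(v)$, be the run starting at $(v,1)$. By (R1) and Lemma~\ref{l:control}, Lemma~\ref{l:flat} applies to its transitions. For small $r$, define $g_1(c)=v$ and
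$$g_1\big([c,1](re^{i\theta})\big)=[v,1]\big(\sigma(\log^2r,\,k\theta)\big).$$
All derivatives of this expression decay faster than any power of $r$, so $g_1$ is $C^\infty$ at $c$. Let $g_1=g$ outside a large smooth disk in $V$. On the annulus in between, interpolate by a smooth covering of degree $k$. Then $g_1$ is a smooth non-recurrent modification with critical value $v$.

\begin{lemma}\label{l:new}
Let $g'=g_1\circ H^{-1}$, where $H$ is a diffeomorphism compactly supported in $V$. For every small $\eps$, the map $g'$ has a binding system of size $\eps$ such that (\ref{e:control}) holds for all runs in which no intermediate state of scale $1$ lies in $V$.
\end{lemma}
\begin{proof}
Take a system of size $\eps$ for $g$ satisfying (\ref{e:control}). For small $\eps$ we have $W_c\subset V$, while the other balls and all binding orbits stay away from $\bar N$. So the data at the other critical points remain valid for $g'$. It remains to supply data at the new critical point. The map $H$ changes transitions by uniformly tame factors, so we do this for $g_1$.

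Let $x=[c,1](re^{i\theta})$ with $r$ small, and let $i=\lfloor\log^2r\rfloor\asymp T^2$. Put $n(x)=1+n_i$ and $y=g^{n_i}(g_1(x))$. By Lemma~\ref{l:flat}(2), the point $g_1(x)$ lies in the pullback at $v$ of a ball of radius $O(s_i/i)$ around $v_i$. By (E1) its orbit stays close to that of $v$ for $n_i$ iterates. So it misses $\bar N$, and (B3) holds.

The transition from $(x,d(x))$ to $(y,s_i)$ is composed of $\beta^{-1}$, the rescaled change of variables $(t,\theta)\mapsto(e^{-\sqrt t},\theta/k)$, and uniformly tame changes of chart. It is therefore $T$-tame. Also $n_i$ and $\log(1/s_i)$ are at most $\poly(T)$.

If $s_i<1$, then $y$ is within $2s_i$ of a critical point $c'$ in the closure of the orbit of $v$. If moreover $2s_i$ is less than the radius of $W_{c'}$ in the present system, put $s(x)=2s_i$. In all other cases $s_i$ is bounded below, and we put $s(x)=1$. This gives (B1) and (B2).

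Apart from a possible initial step or excursion starting in $V$, a run as in the statement is a run for $g$. The estimate follows from (R2) and from (\ref{e:control}) for $g$.
\end{proof}

Binding orbits miss $\bar N$, so a first return to $V$ is a run of this kind. As in Lemma~\ref{l:control}, the return branches of $g_1$ therefore satisfy
\begin{equation}\label{e:null}
\sup\nolimits_{\bar V}\|Db\|\to0\quad\text{as the return time tends to }\infty.
\end{equation}
Finitely many of them may still fail to contract. We must correct these without spoiling the rest.

\medskip\noindent
{\bf Step 2: a cutoff function.}

\begin{lemma}\label{l:cutoff}
For every $\eps>0$ and every neighborhood $N_1$ of $\bar V$, there is a smooth function $u:\riem\to[0,1]$, supported in $N_1$ and equal to $1$ near $\bar V$, such that $|du_x(\xi)|\le\eps|Dg^j(x)\xi|$ whenever $j\ge1$ and $g^j(x)\in V$.
\end{lemma}
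\begin{proof}
It suffices to obtain this with some constant $C'$, independent of $N_1$, in place of $\eps$. Indeed, we can then average many such functions, each supported where the previous one equals $1$.

Fix an open set $N'$ with $\bar V\subset N'\Subset N$, and fix $\eta<\min(\delta_0,\dist(N',\riem\sm N))$. Choose $n$ with $\eps_n<\dist(\bar V,\riem\sm N_1)$; here $\delta_0$ and $\eps_n$ refer to $g$. Let $a(x)\in[0,1]$ be continuous, equal to $0$ if one of $g(x),\dots,g^n(x)$ is in $\bar V$, and equal to $1$ if none of them is in $N'$. Consider the continuous Finsler metric
$$\mathcal F(x,\xi)=|\xi|+a(x)\max_{1\le i\le n}|Dg^i(x)\xi|.$$
If $g^j(x)\in V$, then either $a(x)=0$ or $j>n$. So Lemma~\ref{l:control} gives $\mathcal F(x,\xi)\le C|Dg^j(x)\xi|$, with $C$ independent of $n$.

Take a path from $\partial V$ to $\riem\sm N_1$. Its image under $g^n$ has diameter greater than $\eta$. Stop the path at the first moment when one of its images under $g,\dots,g^n$ has diameter $\eta$. These images start outside $N$, so they miss $N'$. Hence $a=1$ on the stopped path, and its $\mathcal F$-length is at least $\eta$.

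The $\mathcal F$-distance from $\bar V$ to $\riem\sm N_1$ is thus at least $\eta$. Truncating and smoothing the distance function, we get $u$ with $|du|\le3\mathcal F/\eta$.
\end{proof}

\noindent
{\bf Step 3: making all return branches contract.}
We work in a planar coordinate on a neighborhood of $\bar N$. Fix a small $\eps_0$, and call a return branch of $g_1$ {\it large} if $\sup_V\|Db\|>\eps_0$. By (\ref{e:null}) there are finitely many. Let $U\subset V$ be a closed smooth Jordan domain whose interior contains the closures of their return domains. Choose a smooth homotopy $J:U\times[0,1]\to U$ from the identity to a constant. With $u$ from Lemma~\ref{l:cutoff}, put
$$w=\sum_{b_0\text{ large}}u\circ b_0^{-1},\qquad G(x)=J(x,w(x)).$$
If $N_1$ is close enough to $\bar V$, the summands have disjoint supports in $\operatorname{int}U$. We extend $G$ by the identity.

We claim that $N_1$ and $\eps$ can be chosen so that $\|D(G\circ b)\|\le\eps_0$ on $V$ for every return branch $b$. If $b$ is large, $G\circ b$ is constant. Let $b$ not be large. Where $w\circ b=0$, we have $D(G\circ b)=Db$. Where $w\circ b>0$, the point lies in $b_0(N_1)$ for some large $b_0$, and
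$$\|D(G\circ b)\|\le C(J)\big(\|Db\|+\|d(u\circ b_0^{-1}\circ b)\|\big).$$
Return domains have disjoint closures. So by (\ref{e:null}), the first term tends to $0$ uniformly as $N_1$ shrinks to $\bar V$. The map $b_0^{-1}\circ b$ is an inverse branch of an iterate of $g$, along an orbit from $N_1\sm\bar V$ to its first entry to $V$. So the second term is $O(\eps)$. This proves the claim.

Define a metric by $|\xi|_m^2=|DG\,\xi|^2+\eps_1^2|\xi|^2$, where $\eps_1\sup_b\sup_V\|Db\|\le\eps_0$. Lemma~\ref{l:tutte} gives a diffeomorphism $H$, compactly supported in $V$, with $\|D(H\circ b)\|\le2C_*\eps_0$ for every $b$. The constant $C_*$ does not depend on $U$. We could therefore have chosen $\eps_0$ so that these norms are at most $1/2$ in the spherical metric.

The return branches of $g'=g_1\circ H^{-1}$ are exactly the maps $H\circ b$. Take a binding system from Lemma~\ref{l:new}, and cut a run as in (\ref{e:control}) at its states of scale $1$ in $V$. The first and last parts satisfy (\ref{e:control}). Each other part is a first return to $V$. If it has $i$ steps, it contributes at most $\min(1/2,C\lambda^i)\le\lambda_1^i$, for a fixed $\lambda_1<1$. Hence $g'$ is controlled.

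Apply Lemma~\ref{l:control} to a closed smooth disk between $V$ and $N$. It shows that the pieces of $g'$ shrink, so $g'$ is expanding by Lemma~\ref{l:crit}. This completes the proof of Proposition~\ref{p:step}.

\begin{proof}[Proof of Main Theorem I]
Call a critical point {\it settled} if its forward orbit is finite and contains no further critical point. We show that every expanding non-recurrent $f$ is conjugate to a controlled map, by induction on the number of unsettled critical points. If there are none, Proposition~\ref{p:model} and Lemma~\ref{l:base} apply.

Otherwise, let $c$ be $\prec$-maximal among the unsettled points. Then $c\notin P_f$. Proposition~\ref{p:park} gives an expanding modification $f_0$ in which $c$ is replaced by a settled point, and the other critical orbits are unchanged. This map is non-recurrent, so by induction it is conjugate to a controlled map. By Proposition~\ref{p:step}, so is $f$.
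\end{proof}

\section{Concluding remarks}

Some hypothesis on the critical orbits is necessary in Main Theorem I, since periodic critical points rule out a smooth model \cite{Li}. Our argument does not treat critical points which are recurrent but not periodic. For these there is no order in which to restore the critical orbits, and an excursion may contain unboundedly many binding steps.

The critical points constructed in \S\ref{s:release} are infinitely flat, so the resulting maps are not real-analytic. Main Theorem II shows that this can be avoided when the postcritical set is finite. We do not know whether every topologically cxc map of the sphere has a real-analytic model.

\end{document}
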